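\documentclass[12pt]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\BZ{\mathbb Z}
\def\BR{\mathbb R}
\def\BH{\mathbb H}
\def\la{\langle}
\def\ra{\rangle}
\def\cT{\mathcal T}
\def\cS{\mathcal S}
\def\cP{\mathcal P}

\begin{document}

\title[Finitely generated positive cones in knot groups]{On finitely generated positive cones and isolated left orderings of hyperbolic knot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the group of every non-trivial fibered knot has infinitely many left orderings whose positive cone is a finitely generated semigroup. The same holds for all twist knots and for a further family of double twist knots. Hence the group of a hyperbolic knot, such as the figure-eight knot, can have isolated left orderings.
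\end{abstract}

\maketitle

\section*{Introduction}

Interest in the left orderings of knot groups comes largely from the $L$-space conjecture of Boyer, Gordon and Watson \cite{BGW}, which predicts the Dehn surgeries that have left-orderable fundamental group. Tran \cite{Tr} obtained intervals of such surgeries on the double twist knots $J(2m,2n)$ by lifting actions on the circle to actions on the line. That method was developed by Culler and Dunfield \cite{CD}; see \cite{Zh} for a recent account of the problem. Boyer and Clay \cite{BC} relate the surgery problem to the space of all left orderings of the knot group. This paper is about the structure of that space.

A left ordering of a group $G$ is determined by its \emph{positive cone} $\cP=\{\gamma \mid \gamma>1\}$. The positive cones are the subsemigroups with $G=\cP\sqcup\{1\}\sqcup\cP^{-1}$, and they form a compact space $LO(G)$ \cite{Si}. An ordering is \emph{isolated} in $LO(G)$ if finitely many inequalities determine it. This is certainly the case when $\cP$ is finitely generated as a semigroup. If $G$ is countable and left-orderable and has no isolated ordering, then $LO(G)$ is a Cantor set.

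Finitely generated positive cones are rare. They exist in braid groups \cite{DD}, in torus knot groups \cite{Na, It1}, and in groups obtained from certain cyclic amalgams or triangular presentations \cite{It2, De}. Isolated orderings also exist on $F_{2n}\times\BZ$ \cite{MR, MMRT}. In negative curvature the known results point the other way. Free products and closed orientable hyperbolic surface groups have no isolated orderings \cite{Ri, ABR}, and non-abelian limit groups have no finitely generated positive cones \cite{AABR}. No positive cone of an acylindrically hyperbolic group is represented by a regular language of quasi-geodesics \cite{Su}. To our knowledge, no isolated ordering was known on the fundamental group of a finite-volume hyperbolic manifold, or on any non-elementary relatively hyperbolic group.

We show that hyperbolic knot groups have many. Let $\mu$ and $\lambda$ be a meridian and the corresponding canonical longitude of a knot $K$. We use the notation $J(2m,2n)$ of \cite{Tr}, in which $J(2,2)$ is a trefoil.

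\begin{thm}\label{main}
Let $K$ be a knot of genus $g\ge1$ of one of the following types.
\begin{enumerate}
\item[(i)] $K$ is a fibered knot in an integer homology sphere.
\item[(ii)] $K=J(2m,2n)$, where $mn>0$ or $\min\{|m|,|n|\}=1$.
\end{enumerate}
Then $\pi_1(K)$ has infinitely many left orderings with finitely generated positive cone. More precisely, let $k$ be coprime to $2g-1$ with $|k|$ sufficiently large. If $K$ is not fibered, assume also that $k$ has a certain sign, depending only on $K$. Then there is such an ordering whose least positive element is $\mu^{2g-1}\lambda^k$ or its inverse.
\end{thm}

\begin{remark}
a) For these knots $LO(\pi_1(K))$ has infinitely many isolated points, so it is not a Cantor set. If $K$ is hyperbolic, these points lie in infinitely many orbits of the automorphism group. Indeed, $\mathrm{Out}(\pi_1(K))$ is finite, and distinct elements of $\la\mu,\lambda\ra$ are not conjugate.

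b) The closest earlier work is that of Mann and Rivas \cite{MR}, whose isolated orderings of $F_{2n}\times\BZ$ come from the circle action of a once-punctured surface group. The use of a parabolic element as least positive element goes back to \cite{DD, Na}. Twisting a lift by a homomorphism to $\BZ$ is standard \cite{CD}, and it is used in \cite{BGH} to detect slopes. The new point is that finite generation of the ordering passes to the twisted lifts. The argument is modelled on the openness of the Bieri--Neumann--Strebel invariant \cite{BNS}. Circular orderings defined by planar trees appear in \cite{CaD}.

c) We do not prove a new case of the $L$-space conjecture. In fact our orderings neither come from left-orderable surgeries nor are limits of orderings that do (Remark \ref{convex}). We also leave open the knots $J(2m,2n)$ with $mn<0$ and $|m|,|n|\ge2$, and the question whether a non-elementary Gromov hyperbolic group can have an isolated ordering.
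\end{remark}

\subsection*{Plan of the paper}
Section \ref{groups} describes the knot groups, and Section \ref{circular} constructs an invariant circular ordering of their cusps. In Section \ref{long} we lift to the line and study the peripheral subgroup. Sections \ref{fib} and \ref{twist} prove the main finiteness statement, Proposition \ref{key}, for fibered knots and for double twist knots. Theorem \ref{main} is deduced in Section \ref{proof}. For case (i), Sections \ref{dt1}, \ref{dt2} and \ref{twist} are not needed.

\section{Knot groups}\label{groups}

Let $G=\pi_1(K)$ and $P=\la\mu,\lambda\ra\cong\BZ^2$. Let $\phi:G\to\BZ$ be the abelianization, with $\phi(\mu)=1$. The group $H^2(G;\BZ)$ injects into the second cohomology of the knot exterior, so it is zero. We call the elements of $C=G/P$ \emph{cusps}. We write $[\gamma,\gamma']=\gamma\gamma'\gamma^{-1}\gamma'^{-1}$.

\subsection{Fibered knots}
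Here $G=F\rtimes\la\mu\ra$, where $F=\ker\phi$ is the group of the fiber and $\lambda\in F$ is its boundary. Thus $C=F/\la\lambda\ra$, and $\mu$ acts on $C$ through an automorphism of $F$ that fixes $\lambda$.

\subsection{Double twist knots}\label{dt1}
The knots $J(2m,2n)$ with $|m|=|n|=1$ are fibered. For the other knots in (ii), we may exchange $m$ and $n$ and take the mirror image. We therefore assume that
$$m\ge2,\qquad\text{and}\qquad n\ge2\ \text{ or }\ n=\pm1.$$
The knot bounds a plumbing of two unknotted twisted bands, whose complement is a handlebody. This gives the presentation of Lin \cite{Li}. With $A=a^m$ and $B=b^{-n}$, it is
\begin{equation}\label{pres}
G=\la a,b,\mu \mid \mu A\mu^{-1}=Ab^{-1},\ \mu (Ba)\mu^{-1}=B\ra,\qquad \lambda=[A,B].
\end{equation}

A \emph{layer group} is a free group $L=\la x,c\ra$ together with an integer $p\ge2$. Its \emph{lower} and \emph{upper} subgroups are
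$$U=\la x^p,c\ra,\qquad V=\la x^p,cx^{-1}\ra .$$
We regard both as groups of punctured tori with boundary element $\kappa=[x^p,c]=[x^p,cx^{-1}]$, and we call $x^p$ the \emph{core curve}. The group $G$ contains the following layer groups:
$$
\begin{array}{lllll}
L_a: & (x,c,p)=(a,Ba,m), & U=\la A,Ba\ra, & V=\la A,B\ra, & \kappa=\lambda;\\
L_b\ (n\ge2): & (x,c,p)=(b,A,n), & U=\la A,B\ra, & V=\la Ab^{-1},B\ra, & \kappa=B^{-1}\lambda B.
\end{array}
$$
In $L_b$ the element $B$ lies in both $U$ and $V$, so passing from $\lambda$ to $\kappa$ is only a change of base cusp.

If $n\ge2$, then \eqref{pres} presents $G$ as the group of a cycle with vertex groups $L_a$ and $L_b$. If $n=\pm1$, it presents $G$ as an HNN extension of $L_a$. In both cases each upper subgroup is identified with the next lower subgroup, and the identification preserves $\lambda$.

\begin{lemma}\label{basic}
In each of these layer groups, $c$ and $cx^{-1}$ are conjugate in $G$. In each edge group, the two core curves coming from the two adjacent vertex groups form a basis.
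\end{lemma}

\begin{proof}
The first statement is read off from \eqref{pres}. For $n\ge2$ the core curves, up to inversion, are $A,B$ in $\la A,B\ra$ and $A,Ba$ in $\la A,Ba\ra$. For $n=\pm1$ they are $A$ and $\mu^{-1}A\mu=A(Ba)^{\mp1}$ in $\la A,Ba\ra$.
\end{proof}

Let $\cT$ be the Bass--Serre tree of this splitting. We call its vertices \emph{layers} and its edges \emph{surfaces}. Each surface is an upper surface of one endpoint and a lower surface of the other. The \emph{base surfaces} are the edge with stabilizer $\la A,Ba\ra$ and, if $n\ge2$, the edge with stabilizer $\la A,B\ra$. The translate of a base surface by $\gamma\in G$ is said to have \emph{level} $\phi(\gamma)$.

The $\la\mu\ra$-translates of the base surfaces form a line $\ell$ in $\cT$, which $\lambda$ fixes pointwise. The \emph{line of the cusp} $\gamma P$ is $\gamma\ell$. For a layer $u$ or a surface $e$, let $C_u$ or $C_e$ be the set of cusps whose line contains it. If the layer or surface lies on $\ell$ and has stabilizer $H$, this set is $HP/P=H/\la\lambda\ra$.

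\section{Circular orderings of the cusps}\label{circular}

Let $F$ be the group of a once-punctured surface of positive genus, with boundary element $\lambda$. A complete hyperbolic metric of finite area identifies $F/\la\lambda\ra$ with the dense set of parabolic points in $\partial\BH^2$. Orient $\partial\BH^2$ so that $\lambda$ moves points in the positive direction. We call the resulting circular ordering of $F/\la\lambda\ra$ \emph{standard}. By Nielsen's theorem (see \cite[Chapter 8]{FM}), it does not depend on the metric, and it is preserved by isomorphisms that preserve the boundary element.

\subsection{Fibered knots}
By the above, the standard ordering of $C=F/\la\lambda\ra$ is $G$-invariant.

\subsection{Double twist knots}\label{dt2}
We first order the cusps $L/\la\kappa\ra$ of a layer group. Cutting either of its punctured tori along the core curve gives a pair of pants with group $Q=\la x^p,cx^pc^{-1}\ra$, which contains $\kappa$. The group $L$ splits as a graph of groups with two vertex groups, $Q$ and $\la x\ra$, joined by two edges with group $\la x^p\ra$. Let $\cS$ be the Bass--Serre tree.

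Let $\Pi$ and $\omega$ be the vertices of $\cS$ with stabilizers $Q$ and $\la x\ra$. We call their translates \emph{sheets} and \emph{axes}. The neighbours of $\omega$ are
$$\Pi_{2j}=x^jc^{-1}\Pi,\qquad \Pi_{2j+1}=x^j\Pi\qquad(\text{indices modulo }2p).$$
We attach the cusp $\gamma\la\kappa\ra$ to the sheet $\gamma\Pi$ as a leaf.

The $U$-translates of $\Pi$ span a subtree, which is dual to the decomposition of $\BH^2$ by the lifts of the core curve. The same is true for $V$. In this way every surface $e$ of the layer determines a subtree $\cS_e$. Every sheet lies in exactly one lower surface and one upper surface. At $\omega$, the lower surfaces contain the pairs $\{\Pi_{2j},\Pi_{2j+1}\}$ and the upper surfaces contain the pairs $\{\Pi_{2j+1},\Pi_{2j+2}\}$. Since $p\ge2$, \emph{two distinct surfaces of the layer share at most one sheet}.

The edges at $\Pi$ correspond to the cusps and the boundary geodesics of the universal cover of the pair of pants. Order them circularly as they occur in $\BH^2$; the groups $U$ and $V$ give the same ordering. Order the edges at $\omega$ by their indices, and extend equivariantly. Now $\cS$ is a planar tree, so its leaves are circularly ordered. This gives an invariant circular ordering of $C_u$ for every layer $u$. It restricts to the standard ordering on each of its surfaces.

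Let $e$ be a surface of $u$, and regard $C_e$ as a subset of $\partial\BH^2$. A \emph{$u$-point} is an endpoint of a lift of the core curve of $u$. In a circularly ordered set containing $C_e$, an element $w\notin C_e$ \emph{lies over} $\xi\in\partial\BH^2\setminus C_e$ if $w$ and $\xi$ lie between the same pairs of elements of $C_e$. A cusp of $C_u\setminus C_e$ branches off from $\cS_e$ at an axis, so it lies over a $u$-point.

Let $u'$ be the other endpoint of $e$. By Lemma \ref{basic} the two core curves on $e$ cross. Hence no $u$-point is a $u'$-point, and a ray tending to a $u'$-point crosses infinitely many lifts of the core curve of $u$.

\begin{proposition}\label{order}
There is a unique circular ordering of $C$ that extends the orderings of all the sets $C_u$, and it is $G$-invariant. Suppose that $w\notin C_e$, and let $u$ be the endpoint of $e$ on the side of the line of $w$. Then $w$ lies over a $u$-point of $e$.
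\end{proposition}

\begin{proof}
For a finite subtree $\cT'$, let $C(\cT')$ be the union of the $C_u$ with $u\in\cT'$. Suppose that $C(\cT')$ has a circular ordering extending those of the $C_u$. We first prove the last statement for $u\in\cT'$ and $w\in C(\cT')$, by induction on the distance from $u$ to the line of $w$.

The case $w\in C_u$ was noted above. Otherwise, let $e'$ be the first edge on the path from $u$ to that line, and let $u'$ be its other endpoint. By induction $w$ lies over a $u'$-point $\xi$ of $e'$. This point determines an infinite ray in $\cS_{e'}$, in the tree $\cS$ of the layer $u$. Since $e$ and $e'$ share at most one sheet, the ray is eventually disjoint from $\cS_e$. The cusps of $C_u$ beyond a distant edge of the ray form an interval disjoint from $C_e$. This interval contains two cusps of $C_{e'}$, one on each side of $\xi$, and $w$ lies between them. Hence $w$ lies over the same point of $e$ as they do, and this is a $u$-point.

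Now enlarge $\cT'$ by a layer $u'$, joined to $u\in\cT'$ by a surface $e$. We have $C(\cT')\cap C_{u'}=C_e$. The other cusps of $C(\cT')$ lie over $u$-points, and the other cusps of $C_{u'}$ lie over $u'$-points. These two sets of points are disjoint and $C_e$ is dense. So the two orderings have exactly one common extension. Existence and uniqueness follow by induction, and invariance follows from uniqueness.
\end{proof}

\section{Canonical longitudes}\label{long}

From now on $K$ is of either type. Let $\Omega$ be the unwinding of $C$. This is the totally ordered set made of $\BZ$ consecutive copies of $C$, each cut open at the cusp $P$. Let $z$ be the shift by one copy, so that $\Omega/\la z\ra=C$. If $C$ is a subset of $\BR/\BZ$, then $\Omega$ is its preimage in $\BR$ and $z$ is translation by $1$.

Each element of $G$ lifts to an order-preserving bijection of $\Omega$ that commutes with $z$, and the lift is unique up to powers of $z$. Since $H^2(G;\BZ)=0$, the lifts can be chosen to form an action $\rho$ of $G$. Fix $v\in\Omega$ over the cusp $P$. After multiplying $\rho$ by a power of $z^{\phi}$, we may assume that $\rho(\mu)v=v$.

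The longitude is the boundary of a genus $g$ surface whose cusps carry the standard ordering. The Euler number of a Fuchsian representation is maximal (see \cite{Go}), so
$$\rho(\lambda)v=z^{\eta}v,\qquad\text{where }\eta=\pm(2g-1).$$
For $k\in\BZ$, define another action of $G$ on $\Omega$ by
$$\rho_k(\gamma)=z^{k\phi(\gamma)}\rho(\gamma).$$

\begin{lemma}\label{alpha}
Suppose that $k$ is coprime to $\eta$ and $|k|$ is sufficiently large. Then $\rho_k$ is transitive. The stabilizer of $v$ is generated by an element $\alpha=(\mu^{\eta}\lambda^{-k})^{\pm1}$ such that
$$\rho_k(\alpha)w<w\qquad\text{for all } w\in\Omega\setminus\la z\ra v.$$
\end{lemma}

\begin{proof}
The group $G$ is transitive on $C$ with stabilizer $P$, and $\rho_k(\mu^i\lambda^j)v=z^{ki+\eta j}v$. This proves transitivity and identifies the stabilizer.

The commuting maps $M=\rho(\mu)$ and $\Lambda=z^{-\eta}\rho(\lambda)$ preserve the open interval $J=(v,zv)$. The map $\Lambda$ moves the points of $J$ upwards, and its orbits are unbounded in $J$ in both directions. For fibered knots this holds because $\lambda$ is parabolic. For double twist knots it holds on the cusps of a base surface for the same reason, and hence on all cusps by Proposition \ref{order}.

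Choose $w_0\in J$ and $D\geq 1$ with $\Lambda^{1-D}w_0\le Mw_0\le\Lambda^{D-1}w_0$. Every $w\in J$ lies between two consecutive points of the $\Lambda$-orbit of $w_0$. It follows that $\Lambda^{-D}w\le Mw\le\Lambda^Dw$. Now $\rho_k(\mu^\eta\lambda^{-k})=M^\eta\Lambda^{-k}$. So if $|k|>D|\eta|$, one of the two generators $\alpha$ of the stabilizer satisfies
\begin{equation}\label{cofinal}
\rho_k(\alpha)w\le\Lambda^{-1}w<w\qquad\text{for all }w\in J.
\end{equation}
The lemma follows because $\rho_k(\alpha)$ commutes with $z$.
\end{proof}

\section{Calculations: The case of fibered knots}\label{fib}

An \emph{arc} is a pair $(w,w')$ of points of $\Omega$ with $w<w'<zw$. A \emph{subdivision} of a pair $w<w'$ is a finite chain $w=w_0<\dots<w_r=w'$ whose \emph{pieces} $(w_{i-1},w_i)$ are arcs. In this section and the next we prove the following.

\begin{proposition}\label{key}
There are finitely many arcs $\beta_1,\dots,\beta_N$ and a sign $\varepsilon$ with the following properties. In each of them, every piece has the form $z^j\rho(\gamma)\beta_l$.
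\begin{enumerate}
\item Every arc has a subdivision into such pieces.
\item Every $\beta_i$ has a subdivision in which each piece satisfies $\phi(\gamma)>0$, or satisfies $\phi(\gamma)=0$ and $\varepsilon j<0$.
\item Every $\beta_i$ has a subdivision in which each piece satisfies $\phi(\gamma)<0$, or satisfies $\phi(\gamma)=0$ and $\varepsilon j>0$.
\end{enumerate}
If $K$ is fibered, this holds for both signs $\varepsilon$.
\end{proposition}

\begin{lemma}\label{farey}
Let $F\subset G$ be the group of the fiber or of a base surface. There are finitely many arcs $\beta_l$ such that every arc whose ends are cusps of this surface has a subdivision into arcs $z^j\rho(f)\beta_l$ with $f\in F$.
\end{lemma}

\begin{proof}
Lift an ideal triangulation of the surface to $\BH^2$. An oriented edge determines an arc, up to powers of $z$, going in the positive direction from its first end to its second. Choose one such arc $\beta_l$ for each $F$-orbit of oriented edges.

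The geodesic joining the ends of a given arc is either an edge or crosses finitely many triangles. In the second case these triangles form an ideal polygon. The sides of the polygon on the appropriate side of the geodesic give the required subdivision.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key} for fibered knots]
All cusps belong to the fiber, so Lemma \ref{farey} gives (1) with $\gamma\in F$. Subdivide $\rho(\mu)^{\mp1}\beta_i$ in this way and apply $\rho(\mu)^{\pm1}$. We obtain a subdivision of $\beta_i$ in which every piece has $\gamma\in\mu^{\pm1}F$. This proves (2) and (3), for either $\varepsilon$.
\end{proof}

\section{Calculations: The case of double twist knots}\label{twist}

Let $\beta_1,\dots,\beta_N$ be the arcs given by Lemma \ref{farey} for the base surfaces. We say that an arc \emph{lies in} a surface $e$ if both its ends project to $C_e$. By translating Lemma \ref{farey} we obtain:
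\begin{equation}\label{level}
\text{an arc in a surface of level $t$ subdivides into arcs $z^j\rho(\gamma)\beta_l$ with $\phi(\gamma)=t$.}
\end{equation}

Fix a layer $u$, with the notation of Section \ref{dt2}. The $r$-th \emph{branch} at $\omega$ is the set of cusps of $C_u$ that are reached from $\omega$ through $\Pi_r$. The branches divide the preimage of $C_u$ in $\Omega$ into consecutive intervals $I_r$, $r\in\BZ$, with $zI_r=I_{r+2p}$. The orbits of $x^p$ are unbounded in both directions in each branch.

A \emph{sheet arc} is an arc whose ends are cusps of a single sheet. It lies in both a lower and an upper surface of $u$. A \emph{bridge} is an $L$-translate of an arc from a cusp of $\Pi_r$ in $I_r$ to a cusp of $\Pi_{r+1}$ in $I_{r+1}$. We call it \emph{lower} if $r$ is even and \emph{upper} if $r$ is odd. It lies in a lower or an upper surface accordingly.

\begin{lemma}\label{bridges}
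Every arc with both ends in $C_u$ has a subdivision into sheet arcs and bridges.
\end{lemma}

\begin{proof}
We use induction on the distance in $\cS$ between the sheets of the ends $w$ and $w'$. If it is zero, there is nothing to prove. Otherwise we may assume that $\omega$ lies between the two sheets. Then $w\in I_r$ and $w'\in I_s$ with $r<s<r+2p$. For $r\le i\le s$ choose a cusp $w_i\in I_i$ of $\Pi_i$, with $w<w_r$ and $w_s<w'$. The arcs $(w_i,w_{i+1})$ are bridges, and the induction hypothesis applies to $(w,w_r)$ and $(w_s,w')$.
\end{proof}

\begin{lemma}\label{surfaces}
Every arc has a subdivision into arcs that lie in surfaces.
\end{lemma}

\begin{proof}
We use induction on the distance in $\cT$ between the lines of the two ends. If the lines meet, apply Lemma \ref{bridges}. Otherwise choose a surface $e$ on the segment joining them. By Proposition \ref{order} the two ends lie over distinct points of $e$. So some point strictly between them projects to $C_e$. Its line contains $e$, and is therefore closer to each of the two lines than they are to each other.
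\end{proof}

\begin{lemma}\label{Y}
The map $Y=z^{p-1}\rho(x^p)$ preserves every $I_r$. There is a sign $\varepsilon$, the same for $L_a$ and $L_b$, such that $Y^{\varepsilon}$ moves the cusps of $\Pi_r$ upwards for odd $r$ and downwards for even $r$.
\end{lemma}

\begin{proof}
Let $\hat x$ be the lift of $x$ with $\hat xI_r=I_{r+2}$. The element $c$ takes $\Pi_0$ to $\Pi_1$, and takes $\omega$ to a different neighbour of $\Pi_1$. Hence it maps the complement of the $0$-th branch into the first branch. So $c$ has a lift $\hat c$ with
$$\hat c\,(I_1\cup\dots\cup I_{2p-1})\subset I_1 .$$
In particular $\hat cI_1\subset I_1$ and $z\hat c\hat x^{-1}I_1=\hat cI_{2p-1}\subset I_1$. Thus $\hat c$ and $z\hat c\hat x^{-1}$ are the lifts of $c$ and $cx^{-1}$ with translation number zero.

By Lemma \ref{basic}, $\rho(c)$ and $\rho(cx^{-1})$ have the same translation number, say $j$. Therefore $\rho(c)=z^j\hat c$ and $\rho(cx^{-1})=z^{j+1}\hat c\hat x^{-1}$. This gives $\rho(x)=z^{-1}\hat x$. Hence $Y=z^{-1}\hat x^p$, which preserves every $I_r$.

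In the hyperbolic plane of $U$, the sheets $\Pi_0$ and $\Pi_1$ lie on opposite sides of the geodesic preserved by $x^p$. So $Y$ moves their cusps in opposite directions. The other indices follow because $Y$ commutes with $\hat x$. Finally, the isomorphism between the lower subgroups of $L_a$ and $L_b$ that matches the bases $(x^p,c)$ preserves $\kappa$. It therefore preserves the standard ordering, and the sign is the same for both.
\end{proof}

\begin{lemma}\label{push}
Let $\beta$ be a lower (resp. upper) bridge lying in a surface of level $0$. Then $\beta$ has a subdivision into two sheet arcs and arcs $z^j\rho(\gamma)\beta_l$ with $\phi(\gamma)=0$ and $\varepsilon j<0$ (resp. $\varepsilon j>0$).
\end{lemma}

\begin{proof}
Suppose that $\beta=(w,w')$ is a lower bridge at the axis $h\omega$, where $h\in G$. Put $Y_h=z^{p-1}\rho(hx^ph^{-1})$. By Lemma \ref{Y}, for every $q\ge1$ we have
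$$w<Y_h^{-\varepsilon q}w<Y_h^{-\varepsilon q}w'<w'.$$
The first and last pieces are sheet arcs. Subdivide $\beta$ as in \eqref{level} and apply $Y_h^{-\varepsilon q}$, to obtain a subdivision of the middle piece. Since $\phi(x)=0$, its pieces still have $\phi(\gamma)=0$. Each exponent $j$ has been replaced by $j-\varepsilon q(p-1)$. As $p\ge2$, it suffices to take $q$ large. For an upper bridge, use $Y_h^{\varepsilon q}$ instead.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key} for double twist knots]
Statement (1) follows from Lemma \ref{surfaces} and \eqref{level}.

For (2), consider an arc in a surface $e$ of level $0$. Let $u$ be the layer of which $e$ is a lower surface. All lower surfaces of $u$ have level $0$. Apply Lemma \ref{bridges} in $u$, and then apply Lemma \ref{push} to the lower bridges. Each resulting piece either has the form $z^j\rho(\gamma)\beta_l$ with $\phi(\gamma)=0$ and $\varepsilon j<0$, or lies in an upper surface of $u$.

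Start with $\beta_i$, and repeat this step on those pieces of the second kind whose surface still has level $0$. After at most two steps, all pieces of the second kind lie in surfaces of level $1$. Applying \eqref{level} to them proves (2).

For (3), use in the same way the layer of which $e$ is an upper surface, and apply Lemma \ref{push} to the upper bridges. After at most two steps, the remaining pieces lie in surfaces of level $-1$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

Let $\varepsilon$ be as in Proposition \ref{key}, and fix the finitely many subdivisions in its statements (2) and (3). Choose $k$ coprime to $\eta$ such that $\varepsilon k$ is positive, is large enough for Lemma \ref{alpha}, and exceeds every $|j|$ occurring in these subdivisions.

\begin{lemma}\label{finite}
There are finitely many arcs such that every pair $w<w'$ in $\Omega$ has a subdivision into $\rho_k(G)$-translates of them.
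\end{lemma}

\begin{proof}
We have
\begin{equation}\label{shift}
z^j\rho(\gamma)\beta_l=\rho_k(\gamma)\,z^{d}\beta_l,\qquad\text{where } d=j-k\phi(\gamma).
\end{equation}
By the choice of $k$, we have $\varepsilon d<0$ for all pieces in (2), and $\varepsilon d>0$ for all pieces in (3). Let $E$ be the largest value of $|d|$ among these pieces. Call a pair \emph{good} if it has a subdivision into $\rho_k(G)$-translates of the arcs $z^t\beta_l$ with $|t|\le E$.

We show by induction on $|t|$ that every $z^t\beta_i$ is good. This is clear if $|t|\le E$. If $|t|>E$, choose the subdivision of $\beta_i$ in which every $d$ has the sign opposite to that of $t$, and apply $z^t$ to it. By \eqref{shift}, the pieces are $\rho_k(G)$-translates of arcs $z^{t+d}\beta_l$. Since $|t+d|<|t|$, they are good.

By Proposition \ref{key}(1) and \eqref{shift}, every arc is good. Finally, every pair $w<w'$ has a subdivision into arcs, because there is a point between any point of $\Omega$ and its image under $z$.
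\end{proof}

We now write $\gamma w$ for $\rho_k(\gamma)w$. Let $\alpha$ be as in Lemma \ref{alpha}. Since $\la\alpha\ra$ is the stabilizer of $v$, the set
$$\cP=\{\gamma\in G\mid\gamma v>v\}\cup\{\alpha^i\mid i>0\}$$
is a positive cone, with least element $\alpha$. Let $\mathcal D=\{s\in G\mid v<sv<zv\}$, a subset of $\cP$.

\begin{lemma}\label{coset}
For each $s\in\mathcal D$, the double coset $\la\alpha\ra s\la\alpha\ra$ is contained in a finitely generated subsemigroup of $\cP$.
\end{lemma}

\begin{proof}
For $s\in\mathcal D$ put $s'=s^{-1}\alpha^{-1}s$ and $s''=s\alpha^{-1}s^{-1}$. We have $v<sv<zv$ and $z^{-1}v<s^{-1}v<v$. So Lemma \ref{alpha} gives
$$sv<\alpha^{-1}sv<zv\qquad\text{and}\qquad s^{-1}v<\alpha^{-1}s^{-1}v<v .$$
Apply $s^{-1}$ to the first inequalities and $s$ to the second. We get $v<s'v<zs^{-1}v<zv$ and $v<s''v<sv<zv$. Thus $s'$ and $s''$ lie in $\mathcal D$, and hence so does $(s')''$.

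For $i,j\ge0$ we have
$$\alpha^{-i}s\alpha^{j}=s\,(s')^i\alpha^j\qquad\text{and}\qquad \alpha^{i}s\alpha^{-j}=\alpha^i(s'')^js,$$
and for $i\ge1$, $j\ge0$ we have
$$\alpha^{-i}s\alpha^{-j}=s\,(s')^{i}\alpha^{-j}=s\,(s')^{i-1}\big((s')''\big)^js'.$$
So the double coset lies in the semigroup generated by $\alpha$, $s$, $s'$, $s''$ and $(s')''$.
\end{proof}

We can now finish the proof. Since $\rho_k$ is transitive, we may take the arcs of Lemma \ref{finite} to be the arcs $(v,sv)$, with $s$ in a finite set $S\subset\mathcal D$. Suppose that $\gamma v>v$. Subdivide the pair $v<\gamma v$ into pieces $(\gamma_iv,\gamma_is_iv)$, where $1\le i\le r$ and $s_i\in S$. Then
$$\gamma_1\in\la\alpha\ra,\qquad\gamma_{i+1}\in\gamma_is_i\la\alpha\ra,\qquad\gamma\in\gamma_rs_r\la\alpha\ra .$$
So $\gamma$ is a product of elements of the double cosets $\la\alpha\ra s_i\la\alpha\ra$. By Lemma \ref{coset}, the semigroup $\cP$ is generated by the finite set
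$$\{\alpha\}\cup\{s,\ s',\ s'',\ (s')''\mid s\in S\}.$$

The least element of $\cP$ is $(\mu^{\eta}\lambda^{-k})^{\pm1}$ with $\eta=\pm(2g-1)$, so different values of $k$ give different orderings. All sufficiently large $k$ of sign $\varepsilon$ and coprime to $\eta$ are allowed, and both signs are allowed if $K$ is fibered. Replacing $k$ by $-k$ if $\eta>0$, we obtain Theorem \ref{main}. \qed

\begin{remark}\label{convex}
These orderings have no convex normal subgroup $H$ other than $1$ and $G$. Indeed, if $H\ne1$, then $H$ contains $\alpha$ and all its conjugates, and $Hv$ is convex in $\Omega$. By \eqref{cofinal} and transitivity, each interval $(w,zw)$ is preserved by a conjugate of $\alpha$ whose orbits are unbounded in it in both directions. So $Hv$ contains every such interval that it meets. Therefore $Hv=\Omega$ and $H=G$.

In particular, our orderings are not built lexicographically from an ordering of the fundamental group of a Dehn surgery. Being isolated, they are not limits of such orderings either.
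\end{remark}

\end{document}
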